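# Sampling a polytope with Õ(√d) QR factorizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^d$ be a polytope given by $m$ inequalities. Starting from any interior point, we sample almost uniformly from $K$ using $\tilde O(\sqrt d)$ QR factorizations of row scalings of the constraint matrix and $\tilde O(md^{3/2})$ further operations. The expected time is $\tilde O(md^{\omega-1/2})$. This improves the bound $\tilde O(m^2d^{\omega-1})$ of Gu, Shi, Tian and Yang by a factor $m/\sqrt d$, and matches the Lee–Sidford iteration count for linear programming. We also approximate the volume of $K$ in expected time $\tilde O(md^2/\varepsilon^2)$.

## 1. Introduction

Let
$$K=\{x\in\mathbb R^d:\ s_i(x):=a_i\cdot x-b_i>0,\ 1\le i\le m\}$$
be nonempty and bounded, so that $m>d$. Let $A$ be the matrix with rows $a_i\neq0$. We are given a point $x_0\in K$ and a number $\Gamma$ such that $s_i\le\Gamma s_i(x_0)$ on $K$ for all $i$. If $K$ lies between balls of radii $r_1<r_2$ about $x_0$, then $\Gamma=1+r_2/r_1$ will do.

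The notation $\tilde O$ hides powers of the logarithms of $m$, $\Gamma$ and the inverse accuracy. We fix an admissible matrix multiplication exponent $2<\omega<2.372$.

### Previous results

Lee and Sidford [LS] optimize a linear function over $K$ in $\tilde O(\sqrt d)$ interior-point iterations. Kannan and Narayanan [KN] brought interior-point ideas to sampling, but the iteration counts for sampling have remained at least linear in $d$.

| Source | Iterations, up to logarithms | Start |
|---|---|---|
| Kannan–Narayanan [KN] | $md$ | warm |
| Lee–Vempala [LV] | $md^{2/3}$ | cold |
| Gatmiry–Kelner–Vempala [GKV] | $m^{1/3}d^{4/3}$ | cold |
| Kook [Ko] | $d^{41/16}$ | cold |
| Chen–Kook [CK], Lu [Lu], Song–Zhang (see [CK]) | $d^2$ | warm |
| Gu–Shi–Tian–Yang [GSTY] | $m$ | cold |
| **This paper** | $\sqrt d$ | cold |

An iteration costs $\tilde O(md^{\omega-1})$ operations, amortized in our case. The exception is [GKV], where an iteration is an exact Hamiltonian trajectory.

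For volume, [LV] takes time $\tilde O(m^2d^{\omega-1/3}\varepsilon^{-2})$, and [GKV] uses $\tilde O(m^{1/3}d^{4/3}\varepsilon^{-2})$ trajectories.

The known algorithms for general convex bodies use $d^{5/2}$ or more membership queries to sample from a cold start, and $\tilde O(d^3\varepsilon^{-2})$ queries for volume; see Liu, Peng, Stepin and Tang [LPST]. Our bounds are smaller even if a query is charged only $m$ operations.

### New results

As in [GSTY], we count operations on real numbers. Arithmetic, $\sqrt{\cdot}$, $\exp$, $\log$, and drawing a uniform or Gaussian scalar each cost one operation. We make no claim about bit complexity and do not optimize logarithms.

**Theorem 1.** For $0<\delta<1/2$, there is an algorithm whose output is within total variation distance $\delta$ of the uniform distribution on $K$. It computes $\tilde O(\sqrt d)$ thin QR factorizations of matrices $DA$ with $D$ diagonal, and performs $\tilde O(md^{3/2})$ further operations in expectation. Its expected running time is therefore $\tilde O(md^{\omega-1/2})$.

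With probability at least $1-\delta$, the stored factorizations then yield further independent samples of the same accuracy, in expected time $\tilde O(md^{3/2})$ each.

**Theorem 2.** For $0<\varepsilon<1/2$, one can estimate $\operatorname{vol}K$ within a factor $1\pm\varepsilon$, with probability at least $3/4$, in expected time $\tilde O(md^2/\varepsilon^2)$.

### The idea

The leverage scores of a matrix $QR$ are the squared row norms $\ell_i=|q_i|^2$ of its orthonormal factor. Holodnak, Ipsen and Wentworth [HIW] showed that a row-scaled perturbation changes each leverage score by a small *relative* amount, regardless of the size of that score and of the condition number. The reason is that $DQR\cdot R^{-1}=DQ$, so the triangular factor drops out. We use an elementary one-sided bound for large perturbations, which resembles their result:
$$0<r_j\le r\ \text{ for all }j\quad\Longrightarrow\quad H:=\sum_j\frac{q_jq_j^{T}}{r_j^2}\succeq \frac{I}{r^2},\qquad q_i^TH^{-1}q_i\le r^2\ell_i.\tag{1}$$

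Consider the density proportional to $\prod_i s_i^\alpha$. Ignoring logarithms, the argument has four steps.

1. A few samples determine every mean slack up to a constant factor. Scale the rows of $A$ by these estimates and compute one QR factorization. By (1), the $i$th scaled slack has variance at most $\ell_i/\alpha$, however small $\ell_i$ is.
2. These row-by-row bounds imply that a particle bouncing off individual constraints mixes in time $\alpha^{-1/2}$. This uses a new dimension-free spectral gap, Theorem 3.
3. The $i$th scaled slack moves at speed $\sqrt{\ell_i}$. Since $\sum\ell_i=d$, the simulation needs only $m+\sqrt{md/\alpha}$ inner products.
4. Halving $\alpha$ takes $\sqrt{\min(d,\alpha m)}$ annealing phases. So each halving costs $m\sqrt d$ inner products, down to $\alpha\approx1/m$, where the density is nearly flat.

Several ingredients are borrowed:

- The process is a variant of the local bouncy particle sampler [PW, BVD]. We subtract linear terms from its factors, as with control variates [BFR] and factor fields [LKM].
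- Proving acceleration through a divergence equation follows [CLW, LW, EL]. That method was applied to convex bodies in [LPST].
- Inspecting distant constraints rarely is an idea of Mangoubi and Vishnoi [MV].
- The annealing follows [LoV06, LV].
- Updating two groups of samples alternately is familiar from ensemble samplers [FHLG].

## 2. Conventions and standard facts

Rescale the inequalities so that $s_i(x_0)=1$. For a large absolute constant $C_0$, put
$$L=\lceil C_0\log(m\Gamma/\delta)\rceil,\qquad \eta=e^{-L/100}.$$
A quantity is *negligible* if its modulus is at most $(mL)^C\eta$, where $C$ is an absolute constant independent of $C_0$. Two finite measures are *close* if their difference has negligible total variation. We choose $C_0$ last, so that $(mL)^C\sqrt\eta$ is below any required fixed power of $\delta/m$.

Linear images of log-concave measures are log-concave. We also use the following facts.

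**(F1)** A real log-concave variable $X$ with standard deviation $\sigma$ satisfies $\Pr(|X-\mathbb EX|>t\sigma)\le e^{1-t}$ [LoV07].

**(F2)** If also $X\ge0$, then $\sigma\le\mathbb EX$ and $\Pr(X\le t\,\mathbb EX)\le t$.

To see this, note that $h(t)=-\log\Pr(X>t)$ is convex, with $h(0)=0$ and $\mathbb Eh(X)=1$. Jensen's inequality gives $h(t\,\mathbb EX)\le t$ for $t\le1$. Superadditivity gives $\frac12\mathbb EX^2=\iint_{s,t>0} e^{-h(s+t)}\le(\mathbb EX)^2$.

**(F3)** Under a density proportional to $e^{-U}$ on an open convex set, with $\nabla^2U\succ0$, we have $\operatorname{Var}f\le\mathbb E\,\nabla f^T(\nabla^2U)^{-1}\nabla f$ [BL].

**(F4)** Under a log-concave density proportional to $e^{-U}$ in $\mathbb R^d$, we have $\operatorname{Var}U\le d$. This is due to Nguyen and to Wang; see [FMW].

## 3. A bouncing process with a dimension-free gap

Take finitely many unit vectors $n_k$, open intervals $I_k$, and smooth convex functions $u_k:I_k\to\mathbb R$, called *factors*. Suppose that $\Omega=\{z:n_k\cdot z\in I_k\text{ for all }k\}$ is nonempty and bounded, and that $W(z)=\sum_ku_k(n_k\cdot z)$ tends to infinity at $\partial\Omega$.

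For $\theta\in\mathbb R^d$, let $U=\theta\cdot z+W$. Let $\pi\propto e^{-U}$ on $\Omega$, and let $\bar\pi=\pi\otimes N(0,I)$. Derivatives of $u_k$ are evaluated at $n_k\cdot z$.

The process $(z_t,v_t)$ follows the parabolic flight $\dot z=v$, $\dot v=-\theta$. For each $k$, it jumps by the reflection $v\mapsto v-2(n_k\cdot v)n_k$ at rate
$$\lambda_k(z,v)=\big(u_k'\;n_k\cdot v\big)_+ .$$
The Markov kernel $P$ on $\Omega$ draws $v_0\sim N(0,I)$, draws $\tau$ uniformly from $[0,T]$, and returns $z_\tau$.

**Theorem 3.** Suppose that $\mathbb E_\pi|u_k'|<\infty$ for all $k$. Suppose also that, for some $w_k>0$ and $\Lambda\ge1$,
$$\nabla^2U\succeq T^{-2}I,\qquad (u_k')^2\le w_ku_k'',\qquad \sum_kw_kn_kn_k^T\preceq\Lambda I.$$
Then the process started from $\bar\pi$ is well defined and stationary. The kernel $P$ is $\pi$-reversible and has spectral gap at least $1/(80\Lambda)$.

**Proof.**

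*Step 1: stationarity and reversibility.* Along a flight, the integrated total rate is at least the increase of $W$. So a flight cannot reach $\partial\Omega$ without a jump. For now, kill the process if its jumps accumulate.

Under $\bar\pi$, a path on $[0,t]$ with jump times $t_j$ and labels $k_j$ has density proportional to
$$e^{-W(z_0)}\,e^{-\theta\cdot z_0-|v_0|^2/2}\ \prod_j\lambda_{k_j}(z_{t_j},v_{t_j-})\ \exp\Big(-\int_0^t\sum_k\lambda_k(z_s,v_s)\,ds\Big).$$
The reversed path $(z_{t-s},-v_{t-s})$ has the same density, for three reasons:

- The quantity $\theta\cdot z+|v|^2/2$ is conserved.
- The rate of each jump is unchanged by reversal.
- The difference $\sum_k[\lambda_k(z,v)-\lambda_k(z,-v)]=\nabla W\cdot v$ integrates to $W(z_t)-W(z_0)$.

For fixed times and labels, the map $(z_0,v_0)\mapsto(z_t,-v_t)$ preserves volume. Hence, on survival, the joint law of $(z_0,v_0)$ and $(z_t,-v_t)$ is symmetric.

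In particular, the law at time $t$ is dominated by $\bar\pi$. The expected number of jumps by time $t$ is then at most $t\sum_k\mathbb E_\pi|u_k'|<\infty$. So killing has probability zero, and both claims follow.

*Step 2: a divergence equation.* Let $f$ be smooth and bounded, with $\mathbb E_\pi f=0$ and $\mathbb E_\pi f^2=1$. We claim that there is a smooth vector field $V$ on $\Omega$ with
$$\operatorname{div}V-\nabla U\cdot V=f,\qquad \mathbb E_\pi\big(\|DV\|_F^2+V^T\nabla^2U\,V\big)\le1.\tag{2}$$

For large $j$, the set $\Omega_j=\{U<j\}$ is a smooth convex domain, relatively compact in $\Omega$. On it, solve the Neumann problem
$$\Delta h_j-\nabla U\cdot\nabla h_j=f_j:=f-\mathbb E_\pi[f\mid\Omega_j].$$
The weighted Reilly formula [KM] has a nonnegative boundary term on a convex domain. It therefore gives
$$\int_{\Omega_j}\big(\|\nabla^2h_j\|_F^2+\nabla h_j^T\nabla^2U\,\nabla h_j\big)\,d\pi\le\int_{\Omega_j}f_j^2\,d\pi\le1.$$
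A subsequence of $\nabla h_j$ thus converges weakly in $H^1_{\rm loc}(\Omega)$ to a gradient field $V$. This field solves the equation in (2) in distributions, so it is smooth by elliptic regularity. The inequality in (2) follows from weak lower semicontinuity.

*Step 3: a test function.* Let $F(z,v)=v\cdot V(z)$. Then $\mathbb E[F\mid z]=0$, and (2) gives $\|F\|_2\le T$. All norms here are in $L^2(\bar\pi)$.

Write $g_k=n_k\cdot v$. The generator of the process maps $F$ to
$$G=v^TDV\,v-\theta\cdot V-2\sum_k(u_k'g_k)_+\,g_k\,(n_k\cdot V).$$
A standard Gaussian $g$ satisfies $\mathbb E[2(ag)_+g]=a$. Hence $\mathbb E[G\mid z]=f(z)$ by (2). Moreover,
$$\nabla_vG=(DV+DV^T)v-4\sum_k(u_k'g_k)_+(n_k\cdot V)\,n_k.$$
The last hypothesis of the theorem gives $|\sum_kc_kn_k|^2\le\Lambda\sum_kc_k^2/w_k$ for all real $c_k$. So the second term has mean square over $v$ at most
$$8\Lambda\sum_k\frac{(u_k')^2}{w_k}(n_k\cdot V)^2\le8\Lambda\,V^T\nabla^2U\,V.$$
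By the Gaussian Poincaré inequality,
$$\operatorname{Var}(G\mid z)\le8\|DV\|_F^2+16\Lambda\,V^T\nabla^2U\,V.$$
Therefore $\|G\|_2^2\le1+16\Lambda\le17\Lambda$.

*Step 4: the gap.* Let $F_t,G_t$ be the values of $F,G$ along the stationary process. The flight derivative of $F$ is integrable by (2). The expected sum of the absolute jumps of $F$ on $[0,T]$ is $T\sum_k\mathbb E|u_k'\,n_k\cdot V|$, which is finite by (2) and $(u_k')^2\le w_ku_k''$. Hence $F_t-F_0-\int_0^tG_s\,ds$ is a martingale.

Multiply this martingale by $f(z_0)$ and take expectations. Using $\mathbb E[F\mid z]=0$ and $\mathbb E[f(z_t)G_t]=1$, we obtain
$$\mathbb E\big[(f(z_0)-f(z_T))F_T\big]=T+\int_0^T\mathbb E\big[(f(z_0)-f(z_t))G_t\big]\,dt.$$
Put $b(t)=(\mathbb E(f(z_0)-f(z_t))^2)^{1/2}$, and let $\bar b$ be its average on $[0,T]$. By stationarity $b(T)\le b(t)+b(T-t)$, so $b(T)\le2\bar b$. Cauchy–Schwarz now gives $1\le(2+\sqrt{17\Lambda})\,\bar b$. Thus
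$$\langle f,(I-P)f\rangle_\pi=\frac1{2T}\int_0^Tb(t)^2\,dt\ge\frac{\bar b^2}2\ge\frac1{80\Lambda}.$$
Smooth bounded functions are dense in $L^2(\pi)$, which completes the proof. ∎

## 4. Sampling with one QR factorization

For $\alpha\ge1/(mL)$ and $\beta\ge0$, define on $K$
$$U_{\alpha,\beta}=\alpha\phi+\beta\sum_i(s_i-1),\qquad \phi=-\sum_i\log s_i,\qquad \pi_{\alpha,\beta}\propto e^{-U_{\alpha,\beta}}.$$
Fix $\pi=\pi_{\alpha,\beta}$ throughout this section. Call $c\in K$ a *center* for $\pi$ if
$$|s_i(c)-\mathbb E_\pi s_i|\le\tfrac12\operatorname{sd}_\pi(s_i)\qquad\text{for all }i.$$

Given a center, factor $\operatorname{diag}(s(c))^{-1}A=QR$ and use the coordinates $z=R(x-c)$. Let $q_i$ be the rows of $Q$, and put
$$\ell_i=|q_i|^2,\qquad n_i=q_i/|q_i|,\qquad t_i=q_i\cdot z=\frac{s_i(x)}{s_i(c)}-1.$$
Then $\ell_i\le1$, $\sum\ell_i=d$ and $\sum\ell_in_in_i^T=I$. With $\psi(t)=t-\log(1+t)$, the potential becomes
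$$U_{\alpha,\beta}=\text{const}+\theta\cdot z+\sum_i\alpha\psi(t_i),\qquad \theta=\sum_i(\beta s_i(c)-\alpha)q_i.$$

### 4.1 Leverage scores control the slacks

**Lemma 4.** Let $\sigma_i=\operatorname{sd}_\pi(t_i)$. Then
$$|\mathbb Et_i|\le\sigma_i/2,\qquad \tfrac23\le\mathbb E(1+t_i)\le2,\qquad \sigma_i\le\min\big(2,\ L\sqrt{\ell_i/\alpha}\big).$$

**Proof.** The first claim restates the definition of a center. By (F2), $s_i(c)/\mathbb Es_i\in[\frac12,\frac32]$. This gives the second claim and $\sigma_i\le2$.

By (F1) and a union bound, $\mathbb E\max_j(1+t_j)^2=O(\log^2m)\le L^2$. The Hessian of the potential is $\alpha\sum_jq_jq_j^T/(1+t_j)^2$. So (F3) and (1) give $\sigma_i^2\le L^2\ell_i/\alpha$. ∎

### 4.2 Walls

We confine each $t_i$ to its typical range by two weak barriers. Their positions are slightly randomized, so that two rows are almost never at a wall simultaneously. Put
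$$\rho_i^+=\min\big(2L,\ L^2\sqrt{\ell_i/\alpha}\big),\qquad \rho_i^-=\min(1,\rho_i^+),\qquad \bar y_{i\pm}=1\mp t_i/\rho_i^\pm.$$
Draw $\xi_{i\pm}$ independently and uniformly from $[\eta,2\eta]$, and let $y_{i\pm}=\bar y_{i\pm}-\xi_{i\pm}$. Define
$$\Omega=\{\text{all }y_{i\pm}>0\},\qquad \mathcal C=\{\text{all }\bar y_{i\pm}\ge3\eta\},\qquad \tilde\pi\propto\pi\,1_\Omega\prod_{i,\pm}y_{i\pm}^{\,\eta}.$$
Then $\mathcal C\subset\Omega\subset K$, and $\mathcal C$ does not depend on $\xi$. Also put
$$\zeta=\eta^3,\qquad y_i=\min(y_{i+},y_{i-}),\qquad \hat y_i=\max(y_i,\zeta).$$

**Lemma 5.** For every $\xi$:

(a) $\pi(\mathcal C)\ge1-10m\eta$, and $\tilde\pi$ is close to $\pi$.

(b) $\tilde\pi\le2\pi$ everywhere, and $\pi\le\frac32\tilde\pi$ on $\mathcal C$.

(c) $\mathbb E_{\tilde\pi}[1/\hat y_i]\le L$ and $\mathbb E_{\tilde\pi}[\eta/y_{i\pm}]\le4$.

**Proof.** Consider one wall, with variables $\bar y$ and $y$. There are two cases.

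- Its radius $\rho_i^\pm$ equals $\rho_i^+$, which is at least $L\sigma_i$. Then Lemma 4 and (F1) give $\pi(\bar y<\frac12)\le e^{(3-L)/2}$.
- Otherwise $\bar y=1+t_i$, and (F2) applies.

In both cases $\mathbb E_\pi\bar y\ge\frac23$ and $\pi(\bar y<3\eta)\le5\eta$. This bounds $\pi(\mathcal C)$.

Each $y$ is at most $3L$ on $\Omega$ and at least $\eta$ on $\mathcal C$. Both $(3L)^{2m\eta}$ and $\eta^{2m\eta}$ differ negligibly from 1. This proves (a) and (b). It also shows that $\tilde\pi\le2y^\eta\pi$ on $\Omega$, for each single wall.

Under $\pi$ conditioned on $y>0$, the variable $y$ is log-concave with mean at least $\mathbb E_\pi y\ge\frac12$. So (F2) gives $\pi(0<y\le t)\le2t$. Consequently $\mathbb E_\pi[1_{y>0}h(y)]\le2\int_0^{1/2}h$ for every nonincreasing $h\ge0$. Thus
$$\mathbb E_{\tilde\pi}[1/\hat y_i]\le8\big(1+\log(1/\zeta)\big)\le L,\qquad \mathbb E_{\tilde\pi}[\eta/y]\le4\int_0^{1/2}\eta t^{\eta-1}dt\le4.\qquad∎$$

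We now apply Theorem 3 to $\tilde\pi$. Row $i$ contributes three factors with direction $n_i$, all defined on the interval where $y_{i+},y_{i-}>0$:
$$u_i=\alpha\psi(t_i),\qquad u_{i\pm}=-\eta\log y_{i\pm}.$$
Since $\psi'(t)^2/\psi''(t)=t^2$ and $\alpha t_i^2\le L^4\ell_i$, we may take $w_i=L^4\ell_i$ and $w_{i\pm}=\eta$. Since $1+t_i\le3L$, (1) bounds the Hessian below by $\alpha I/(3L)^2$. So we may take
$$\Lambda=2L^4,\qquad T=3L/\sqrt\alpha.$$

It remains to check integrability. Define
$$S_i=L^3\big(\sqrt\alpha+\sqrt{\ell_i}\big),\qquad M=T\sum_iS_i\le3L^4\big(m+\sqrt{md/\alpha}\big).\tag{3}$$
On $\Omega$ we have $1+t_i\ge\bar y_{i-}$ when $t_i\le0$, and $1+t_i\ge\bar y_{i+}$ when $t_i\ge0$. Hence $1+t_i\ge\hat y_i$. Differentiating with respect to $n_i\cdot z$ gives
$$|y_{i\pm}'|\le\frac{S_i}L,\qquad |u_i'|=\frac{\alpha\sqrt{\ell_i}\,|t_i|}{1+t_i}\le\frac{S_i}{L\hat y_i},\qquad |u_{i\pm}'|\le\frac{\eta S_i}{L\,y_{i\pm}}.\tag{4}$$
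By Lemma 5(c), summing over all $3m$ factors,
$$T\sum_k\mathbb E_{\tilde\pi}|u_k'|\le2M.\tag{5}$$
So Theorem 3 applies, and the lazy kernel $(I+P)/2$ has gap at least $1/(320L^4)$.

### 4.3 Fast simulation

Call a trajectory on $[0,T]$ *tame* if at all times:

(i) $|n_i\cdot v|\le L$ for all $i$;

(ii) at most one row has $y_i\le3\zeta$.

**Lemma 6.** Draw $\xi$, and start the process from $\tilde\pi\otimes N(0,I)$. The trajectory is tame except with negligible probability. It can be simulated exactly, up to time $T$ or the first failure of tameness, with $\tilde O(dM)$ expected operations.

**Proof.**

*Tameness.* The set $B$ of velocities violating (i) has Gaussian measure at most $2me^{-L^2/2}\le\eta^2$. The velocity is affine in time between jumps. So it suffices to check (i) at times $0$ and $T$, and just before and after each jump.

Reflections preserve Gaussian measure. By stationarity, Cauchy–Schwarz and (5), the expected number of jumps that start or end in $B$ is at most $2\eta\,T\sum_k\mathbb E|u_k'|\le4M\eta$.

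Now suppose that (i) holds and (ii) fails. By (4), each $y_i$ is $S_i$-Lipschitz in time. So two rows have $y_i\le4\zeta$ for a duration of at least $\zeta T/M$.

For a fixed $z$, the probability over $\xi$ that two wall variables lie in $(0,4\zeta]$ is at most $(2m)^2(4\zeta/\eta)^2$. Since $\tilde\pi\le2\pi$ and $\pi$ does not depend on $\xi$, the expected duration is at most $128m^2T\zeta^2/\eta^2$. Markov's inequality bounds the probability of this case by $128m^2M\eta$. Since $M\le(mL)^{O(1)}$, both failure probabilities are negligible.

*The simulation.* Each row is inspected at time 0. At an inspection of row $i$, compute $Y=\hat y_i$ and schedule the next inspection of that row $Y/(2S_i)$ later. As long as (i) holds, $\hat y_i$ stays in $[Y/2,3Y/2]$ until then. There are two cases.

- **$Y>2\zeta$.** By (4), each of the row's three jump rates is at most $2S_i/Y$. For each factor, propose jumps at the times of a Poisson process of that rate. Accept a proposal with probability $\lambda_k/(2S_i/Y)$.

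- **$Y\le2\zeta$.** Treat $u_i$ as in the first case, and generate the two wall jumps directly. The integrated rate of a wall is $\eta$ times the total decrease of $\log y$. Along a flight $y$ is quadratic in time, so it has at most one interval of decrease. The jump occurs if and when $y$ falls by the factor $e^{-E/\eta}$ within that interval, where $E$ is a standard exponential variable. Finding this time means solving a quadratic equation. Redraw these two clocks after every jump.

In the second case $y_i\le3\zeta$ until the next inspection. So on a tame trajectory at most one row is in that case at any time. If two are, we abort.

Until tameness fails, this procedure has exactly the required jump intensities. With a priority queue, each inspection, proposal and jump costs $O(d+\log m)$.

*The cost.* The integral of $S_i/\hat y_i$ over a completed inspection interval is at least $1/3$. So row $i$ is inspected at most $1+3\int_0^TS_i/\hat y_i\,dt$ times. By Lemma 5(c), the expected total number of inspections is at most $m+3LM$. Each inspection interval produces at most three proposals in expectation. By (5), the expected number of jumps is at most $2M$. ∎

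Define the operation **Move** as follows: draw $\xi$, then apply $L^6$ steps of $(I+P)/2$. An input outside $\Omega$ is returned unchanged.

**Proposition 7.** Let the input to Move be distributed according to a measure $\mu\le2\pi$ of mass $|\mu|\le1$. Then the output measure is close to $|\mu|\pi$. Outside an exceptional event of negligible measure, the simulation agrees with Move. Its expected cost, restricted to the complement of that event, is
$$\tilde O\big(d\,(m+\sqrt{md/\alpha})\big).$$

**Proof.** Discard the negligible mass outside $\mathcal C$. By Lemma 5(b), the rest is dominated by $3\tilde\pi$ for every $\xi$. This domination persists at every step.

After $L^6$ steps, the density with respect to $\tilde\pi$ is within $3e^{-L^2/320}\le\eta$ of its mean in $L^2(\tilde\pi)$. With Lemma 5(a), this proves the first claim.

At each step, the failure probability and expected cost are at most three times their stationary values. Lemma 6 and (3) give the remaining claims. ∎

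## 5. Annealing

Start at $\alpha_0=\beta_0=\eta^{-2}$ and proceed in three stages.

- **Stage I.** Decrease $\alpha=\beta$ together to $d/m$.
- **Stage II.** Keep $\alpha=d/m$. Decrease $\beta$ to $\eta/\Gamma$, then set $\beta=0$ in one extra step.
- **Stage III.** Keep $\beta=0$. Decrease $\alpha$ to $1/(mL)$.

Apart from the extra step, step $j$ divides the moving parameters by $1+h_j$, where
$$h_j=\frac1{2L\sqrt{1+\min(d,\alpha_{j-1}m)}}.$$
A step is shortened if it would overshoot its target.

Write $U_j$, $\pi_j$ and $Z_j=\int_Ke^{-U_j}$, for $0\le j\le J$, for the resulting potentials, distributions and normalizing constants.

The schedule consists of $O(L)$ halvings. In Stages I and II we have $\sqrt{md/\alpha}\le m$. A halving in Stage III takes $O(L\sqrt{1+\alpha m})$ steps, and
$$\sqrt{1+\alpha m}\,\sqrt{md/\alpha}\le m\sqrt{d(L+1)}.$$
Therefore
$$J=O(L^2\sqrt d),\qquad \sum_{j=1}^J\big(m+\sqrt{md/\alpha_j}\big)=\tilde O(m\sqrt d).\tag{6}$$

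**Lemma 8.** The density ratio $r_j=\pi_{j-1}/\pi_j$ satisfies $\operatorname{Var}_{\pi_j}r_j\le2/L^2$ and $\pi_{j-1}(r_j>2)\le\eta$.

**Proof.** The quantity $\nabla\phi^T(\nabla^2\phi)^{-1}\nabla\phi$ is the squared norm of an orthogonal projection of the all-ones vector in $\mathbb R^m$. So (F3) gives
$$\operatorname{Var}_{\pi_{\alpha,\beta}}\phi\le m/\alpha.\tag{7}$$
Let $\Delta=U_{j-1}-U_j$. We claim that $\operatorname{Var}\Delta\le L^{-2}$ under the density proportional to $e^{-U_j-s\Delta}$, for every $s\ge0$. This density is $\pi_{\alpha,\beta}$ for some $\alpha\ge\alpha_j$ and $\beta\ge\beta_j$.

- In Stage I, $\Delta=h_jU_j$, and (F4) gives $\operatorname{Var}\Delta\le h_j^2d$.
- In Stage II, $\beta\sum(s_i-1)=U_{\alpha,\beta}-\alpha\phi$ has variance at most $2d+2\alpha m=4d$, by (F4) and (7). So $\operatorname{Var}\Delta\le4h_j^2d$. In the extra step, $\Delta$ ranges over an interval of length at most $m\eta$.
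- In Stage III, (7) gives $\operatorname{Var}\Delta\le h_j^2\alpha_jm$.

This proves the claim.

Now $\kappa(s)=\log\mathbb E_{\pi_j}r_j^s$ vanishes at $0$ and $1$, and $\kappa''\le L^{-2}$ on $[0,\infty)$. Hence $\kappa(s)\le s(s-1)/(2L^2)$ for $s\ge1$. Taking $s=2$ gives the variance bound. Taking $s=L+1$ gives $\pi_{j-1}(r_j>2)\le e\,2^{-L}\le\eta$. ∎

Thus, after discarding negligible mass, Proposition 7 applies with target $\pi_j$ to any input measure dominated by $\pi_{j-1}$.

**Lemma 9.** Let $N=L^2$. The average of $N$ independent samples from $\pi_{j-1}$, or from $\pi_j$, is a center for $\pi_j$ with probability at least $1-\eta$.

**Proof.** Let $X$ be $s_i$, standardized under $\pi_j$. Under either sampling law, Cauchy–Schwarz, Lemma 8 and (F1) give
$$|\mathbb EX|\le2/L,\qquad \Pr(|X|>t)\le\sqrt{2e^{1-t}}.$$
By Bernstein's inequality for subexponential variables, the sample mean of $X$ exceeds $\frac12$ in modulus with probability at most $2e^{-cN}$, for an absolute constant $c>0$. Take a union bound over $i$. ∎

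The next two lemmas handle the ends of the schedule.

**Lemma 10.** Let $A=Q_0R_0$. Then $\pi_0$ is close to the law of $x_0+\eta R_0^{-1}g$, where $g\sim N(0,I)$. Moreover, $Z_0$ is approximated with negligible relative error by
$$\hat Z_0=\eta^d\,|\det R_0|^{-1}\int_{\mathbb R^d}e^{-|g|^2/2}\,dg.$$

**Proof.** In the variable $g$, we have $U_0=\eta^{-2}\sum_i\psi(\eta\,q_i\cdot g)$, where now $q_i$ are the rows of $Q_0$. Extend $U_0$ by $+\infty$ outside $K$.

Since $|\psi(t)-t^2/2|\le|t|^3$ for $|t|\le\frac12$,
$$\big|U_0-|g|^2/2\big|\le\eta r^3\qquad\text{for }|g|\le r:=dL.$$
By convexity, both $U_0$ and $|g|^2/2$ are at least $r|g|/4$ for $|g|\ge r$. Using $|g|\ge\|g\|_1/\sqrt d$,
$$\int_{|g|\ge r}e^{-r|g|/4}\,dg\le e^{-r^2/8}\big(16\sqrt d/r\big)^d\le\eta.$$
So $\int|e^{-U_0}-e^{-|g|^2/2}|\,dg$ is a negligible fraction of $\int e^{-|g|^2/2}\,dg$. ∎

**Lemma 11.** Let $p(x)=\min(1,e^{U_J(x)-1})$. Then $p\ge e^{-2}$. A sample from $\pi_J$, conditioned on being accepted with probability $p$, is close to uniform. Also, $eZ_J\,\mathbb E_{\pi_J}p$ equals $\operatorname{vol}K$ up to negligible relative error.

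**Proof.** We have $e^{-U_J}=\prod_is_i^{1/(mL)}\le\Gamma^{1/L}\le e$, which gives $p\ge e^{-2}$.

The set $x_0+(1-e^{-L})(K-x_0)$ contains all but a fraction $de^{-L}$ of $K$. On it, every $s_i$ is at least $e^{-L}$, so $e^{-U_J}\ge1/e$. Thus $p\,e^{-U_J}=\min(e^{-U_J},1/e)$ equals $1/e$ on that set, and is at most $1/e$ elsewhere. Both remaining claims follow. ∎

## 6. Proofs of the main theorems

### Proof of Theorem 1

The algorithm keeps two groups $\mathcal X$ and $\mathcal Y$ of $N$ points each.

1. Draw all $2N$ points independently from the Gaussian of Lemma 10.
2. For $j=1,\dots,J$, do the following with target $\pi_j$.
   - Let $c$ be the average of $\mathcal X$, and compute its QR factorization. Apply Move independently to each point of $\mathcal Y$.
   - Let $c'$ be the average of the updated $\mathcal Y$, and compute its QR factorization. Apply Move independently to each point of $\mathcal X$.
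3. Accept each $x\in\mathcal X$ with probability $p(x)$. Output the first accepted point, or $x_0$ if there is none.

*Correctness.* First analyze the algorithm with exact Move operations. Suppose that, at the start of phase $j$, all $2N$ points are independent with law $\pi_{j-1}$.

By Lemma 9, $c$ is a center except with probability $\eta$. Condition on $\mathcal X$, which is independent of $\mathcal Y$, and apply Lemma 8 and Proposition 7. The joint law after the first half of the phase is close to $\pi_{j-1}^{\otimes N}\otimes\pi_j^{\otimes N}$.

Under this product law, the same argument applies with the groups exchanged. So the joint law after the second half is close to $\pi_j^{\otimes2N}$.

The errors add over the phases. By Lemma 10, the final joint law is therefore close to $\pi_J^{\otimes2N}$. All points are rejected with probability at most $(1-e^{-2})^N\le\eta$. By Lemma 11, the output is close to uniform.

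*Cost.* There are $2J+1$ factorizations. In exact arithmetic each costs $O(md^{\omega-1})$, through the Gram matrix and its Cholesky factor.

At the start of each half-phase, discard an event of negligible probability so that the law of the points is dominated by the corresponding product law. Also discard the events that an average is not a center, and the exceptional events of Proposition 7. The discarded events have negligible total probability. Outside them, the simulation is exact, and its expected cost is $\tilde O(md^{3/2})$ by (6).

To control the cost on the discarded events, output $x_0$ if the simulation aborts, meets an undefined operation, or reaches $\eta^{-1/2}$ operations. These events then contribute at most 1 to the expected cost. By Markov's inequality, this rule changes the output with probability at most $(mL)^{O(1)}\sqrt\eta$. For large $C_0$, the total error is below $\delta$.

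*Further samples.* Store the first factorization of each phase. Except with negligible probability, all of them come from centers. Given this, run $N$ fresh points through the stored phases and apply step 3. The same analysis applies, and no new factorization is needed. ∎

### Proof of Theorem 2

Take $\delta=\varepsilon$. Run the algorithm once, and condition on the stored factorizations coming from centers.

A *run* draws $X_0$ from the initial Gaussian, and obtains each $X_j$ from $X_{j-1}$ by Move with target $\pi_j$. The law of $X_j$ is close to $\pi_j$. Make $n=\lceil10^4J/\varepsilon^2\rceil$ independent runs. With bars denoting averages over the runs, output
$$\widehat{\operatorname{vol}}=\frac{e\,\hat Z_0\ \overline{p(X_J)}}{\prod_{j=1}^J\overline{e^{(U_j-U_{j-1})(X_j)}}}.$$
Since $e^{U_j-U_{j-1}}=r_jZ_{j-1}/Z_j$, Lemmas 10 and 11 give, up to negligible relative error,
$$\frac{\widehat{\operatorname{vol}}}{\operatorname{vol}K}=\frac{\overline{p(X_J)}}{\mathbb E_{\pi_J}p}\ \prod_{j=1}^J\Big(\overline{r_j(X_j)}\Big)^{-1}.\tag{8}$$

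Put $Y_j=\min(r_j(X_j),2)$. By Lemma 8, both $\Pr(Y_j\ne r_j(X_j))$ and $\mathbb EY_j-1$ are negligible.

For $i<j$, consider the measure $B\mapsto\mathbb E[\frac12Y_i\,1_{X_{j-1}\in B}]$. It is dominated by the law of $X_{j-1}$. After discarding negligible mass, it is therefore dominated by $2\pi_j$. Applying Proposition 7 to it shows that $\mathbb EY_iY_j-1$ is negligible.

Let $e_j=\overline{Y_j}-1$. The runs are independent and $|Y_j-1|\le1$. So $\mathbb Ee_j^2\le1/n$ up to a negligible term, and $\mathbb Ee_ie_j$ is negligible for $i\ne j$. Hence
$$\mathbb E\Big(\sum_je_j\Big)^2\le2\cdot10^{-4}\varepsilon^2,\qquad \mathbb E\sum_je_j^2\le2\cdot10^{-4}\varepsilon^2.$$
With probability at least $0.97$, both $|\sum e_j|$ and $\sum e_j^2$ are at most $\varepsilon/10$. In that case $|\sum_j\log(1+e_j)|\le\varepsilon/5$.

Since $e^{-2}\le p\le1$, the relative variance of $\overline{p(X_J)}$ is at most $e^2/n$. So the first factor in (8) lies in $1\pm\varepsilon/9$ with probability at least $0.9$.

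Simulate each run with the cutoff rule used for Theorem 1. For large $C_0$, the total probability of a bad stored factorization, a truncated $Y_j$, or a simulation failure is below $0.01$. So (8) lies in $1\pm\varepsilon$ with probability at least $3/4$.

The expected cost is
$$\tilde O\big(md^{\omega-1/2}+n\,md^{3/2}\big)=\tilde O(md^2/\varepsilon^2),$$
because $\omega<5/2$. ∎
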